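# On Exact Optimal Transport: A Strongly Polynomial Algorithm with $m^{5/3+o(1)}$ Operations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the number of arithmetic operations needed to solve the optimal transport (OT) problem exactly when both the costs and the marginals are arbitrary real numbers. For $n$ atoms and $m$ admissible pairs, we give a Las Vegas algorithm that uses $(nm^{2/3}+m\sqrt n)\,m^{o(1)}$ operations in expectation. Consequently, capacity-constrained OT and the general minimum-cost flow problem can be solved in strongly polynomial time $m^{5/3+o(1)}$. This improves Orlin's bounds of $\widetilde O(nm)$ and $\widetilde O(m^2)$ by a polynomial factor at every density. The main ingredient is an algorithm that transports mass among $k$ vertices of a graph in time $(m\sqrt k+k^2)\,m^{o(1)}$, without computing all their pairwise distances.

## 1 Introduction

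Discrete optimal transport asks for the cheapest coupling of two finitely supported probability measures. It is one of the oldest linear programs. Its use for comparing distributions in statistics and machine learning has renewed a basic question: how many arithmetic operations does it require?

Much recent work answers this question up to an additive tolerance $\varepsilon$. Following Cuturi (2013), Altschuler et al. (2017) obtained $\widetilde O(n^2\varepsilon^{-3})$ for the Sinkhorn and Greenkhorn algorithms. Dvurechensky et al. (2018) lowered the Sinkhorn bound to $\widetilde O(n^2\varepsilon^{-2})$. Lin, Ho and Jordan (2019), our starting point, did the same for Greenkhorn and obtained $\widetilde O(n^{5/2}\varepsilon^{-1})$ by accelerated mirror descent. Jambulapati et al. (2019) reached $\widetilde O(n^2\varepsilon^{-1})$ with a first-order method. For integer data, the almost-linear flow algorithms of Chen et al. (2022) and van den Brand et al. (2023) are exact, but their running times grow with the bit length of the input.

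A *strongly polynomial* bound depends on neither a tolerance nor a bit length. Tardos (1985) gave the first such bound for minimum-cost flow. The best published bounds are due to Orlin (1993): $\widetilde O(nm)$ for transport and $\widetilde O(m^2)$ with capacities. Later progress concerns problems with only one kind of real data. With real capacities and no costs, maximum flow takes $O(nm)$ time (Orlin, 2013; see Karczmarz and Pilarski, 2026, for a recent account), and bipartite $b$-matching takes $n^{\omega+o(1)}$ time (Dadush et al., 2026). With real costs and a single source, the work begun by Fineman (2024) has led to almost-linear time (Hair et al., 2026).

**Our Contributions.**

1. We solve OT with real costs and real marginals in $(nm^{2/3}+m\sqrt n)\,m^{o(1)}$ expected operations. Minimum-cost flow with real costs and real capacities then takes $m^{5/3+o(1)}$ operations (Theorem 5.2).
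2. We solve transport among $k$ vertices of an $m$-arc graph in $(m\sqrt k+k^2)\,m^{o(1)}$ operations (Theorem 4.7). The algorithm predicts the optimal dual variables from random short walks in a reachability relation, and corrects the predictions on much smaller networks.
3. As subroutines, we give almost-linear algorithms for the two cases in which either the costs or the marginals are small integers (Theorem 3.6).

**Organization.** Section 2 fixes the model and records two stability lemmas. Section 3 develops the subroutines. Section 4 treats few terminals, and Section 5 deduces the main theorem. Section 6 lists open questions.

**Notation.** For weights $\ell$, let $\|x\|_\ell=\sum_e\ell_e|x_e|$. We write $\widehat O(a)$ for $a\cdot m^{o(1)}$, while $\widetilde O$ hides logarithmic factors. A number is *small* if its absolute value is $m^{O(1)}$. "With high probability" means with probability at least $1-m^{-a}$, for any desired constant $a$. We assume that $m\ge n$ and that $m$ exceeds an absolute constant.

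## 2 The Optimal Transport Problem

Given probability vectors $r,c$ and a set $E$ of $m$ admissible pairs, the OT problem is
$$\min\ \langle C,X\rangle\quad\text{s.t.}\quad X\mathbf 1=r,\quad X^\top\mathbf 1=c,\quad X\ge0,\quad X_{ij}=0\ \text{ for }(i,j)\notin E. \tag{1}$$

Minimum-cost flow reduces to (1) with $O(m)$ atoms and pairs. An arc $uv$ of capacity $a$ becomes a sink of demand $a$, fed from $u$ at cost $C_{uv}$ and from $v$ at cost zero, and the supply of $v$ increases by $a$.

Adding a constant to the costs in (1) makes them nonnegative. It therefore suffices to solve the *transshipment* problem. Here we are given a digraph $G=(V,E)$ with costs $C\ge0$ and demands $b$, and we seek a cheapest flow $x\ge0$ with net inflow $b$. We make $G$ strongly connected by adding arcs of cost $1+\sum_eC_e$ to and from one vertex. An optimal flow uses them only if the original instance is infeasible.

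A *potential* $\pi$ gives the arc $e=uv$ the *slack* $s^\pi_e=C_e+\pi_u-\pi_v$. An arc of slack zero is *tight*. For a network $N$, let $\operatorname{err}_N(\pi)$ be the least $\alpha\ge0$ such that all slacks are at least $-\alpha$ and $b$ can be routed on arcs of slack at most $\alpha$. Thus $\pi$ is dual optimal exactly when $\operatorname{err}_N(\pi)=0$.

We call $b$ *nondegenerate on* $K\subseteq V$ if it vanishes outside $K$ and $b(S)\neq0$ whenever $\emptyset\ne S\subsetneq K$. In that case the support of every feasible flow connects $K$. Write $\|\pi\|=\max_K\pi-\min_K\pi$.

**Lemma 2.1.** *If $b$ is nondegenerate on $K$, then $\|\pi-\pi'\|\le|V(N)|\,(\operatorname{err}_N(\pi)+\operatorname{err}_N(\pi'))$.*

*Proof.* Call the two errors $\alpha$ and $\alpha'$. If the bound fails, the values of $\pi'-\pi$ have a gap longer than $\alpha+\alpha'$ with elements of $K$ on both sides. Let $S$ be the set of vertices above the gap. If $b(S)>0$, some arc entering $S$ has $s^\pi\le\alpha$, and hence $s^{\pi'}<-\alpha'$. If $b(S)<0$, some arc leaving $S$ has $s^{\pi'}\le\alpha'$, and hence $s^\pi<-\alpha$. Both are impossible. ∎

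**Lemma 2.2.** *If $x'$ is optimal for $b'$ and $x'_e>\|b-b'\|_1$, then $e$ is tight for every optimal potential for $b$.*

*Proof.* Take an optimal flow $x$ for $b$ that minimizes $\|x-x'\|_1$. A cycle in a flow decomposition of $x-x'$ would have cost zero and could be removed. Hence $\|x-x'\|_\infty\le\|b-b'\|_1$, so $x_e>0$. ∎

**The model.** Real numbers are only added, subtracted, compared, and multiplied or divided by integers of polylogarithmic length. Bit lengths therefore stay polynomial on rational inputs. Small ratios are rounded by binary search. Every subroutine is stopped when it exceeds the time bound proved for its legitimate inputs.

We use the *integer solver* of van den Brand et al. (2023). It finds optimal flows and potentials for a $k$-arc instance in time $\widehat O(k)$ when the data are integers of $\operatorname{polylog}m$ bits.

## 3 A Predictor-Corrector Algorithm for Partly Integral Data

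The algorithm of this section is an $\ell_1$ interior-point method in the style of Chen et al. (2022). It eliminates an arc when its variable becomes large, as Chen et al. (2024) do for strongly connected components.

### 3.1 General setup

Let $(\nabla h)_{uv}=h_u-h_v$. Let $W$ be either the space of circulations (the *cycle case*) or the space of vectors $\nabla h$ (the *cut case*). For a real vector $d$ and a small integer vector $w$, consider the dual pair
$$\min\{w^\top x: x\in d+W,\ x\ge0\},\qquad \min\{d^\top y: y\in w+W^\perp,\ y\ge0\}. \tag{2}$$
We assume that both problems are feasible, and we seek an optimal $y$. In the cycle case, $y$ is an optimal slack vector for integer costs and real demands. In the cut case, it is an optimal flow for integer demands and real costs.

To *free* an arc is to project its coordinate away. This contracts the arc in the cycle case and deletes it in the cut case. Define
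$$|d|=\min_{x\in d+W}\|x\|_1,\qquad \operatorname{opt}(d)=\min_{x\in d+W}\|x\|_\ell .$$
Let $\sigma_D(d)$ be the least value of $|d|$ obtainable by freeing at most $D$ arcs. The class $d+W$ is *$k$-sparse* if it is given by $k$ vertex demands (cycle case) or by values on $k$ arcs (cut case).

We use the following published data structures.

**Theorem 3.1** (Chen et al., 2024; van den Brand et al., 2024). *There is $\gamma=m^{o(1)}$ with the following property. Let a graph with at most $m$ arcs undergo polynomially many insertions and deletions. Let its lengths $\ell>0$ and gradients $g$ be small multiples of $m^{-O(1)}$, and let arc directions only fix signs. The following can be maintained deterministically, with preprocessing time $\gamma m$ and amortized update time $\gamma$.*

*(a) A forest whose edges are copies of arcs or join copies of one vertex. Each arc has at most $\gamma$ copies, and each vertex has at most $\gamma$ designated copies. Any two connected vertices have designated copies whose forest distance is at most $\gamma$ times their distance.*

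*(b) A capacitated tree of depth at most $\gamma$ that contains $V$. The capacity of a tree edge is at least the total length of the arcs crossing its cut. Each $S\subseteq V$ is separated from $V\setminus S$ by tree edges of total capacity at most $\gamma\,\ell(\partial S)$.*

*Call the signed vector $p$ of a forest path, a tree cut or a single arc a* piece*. Its length or capacity $\lambda_p$ is at least $\|p\|_\ell$.*

*(c) An element $p\in W$ with $g^\top p/\lambda_p\le\gamma^{-1}\min_{z\in W}g^\top z/\|z\|_\ell$. It is a tree cut in the cut case. In the cycle case it is a cycle of total length $\lambda_p$, made of at most $\gamma$ pieces of a second forest of arc copies.*

*(d) An implicit vector whose coordinates can be read and to which $\alpha p$ can be added. For a fixed $\eta>0$, an arc $e$ is reported whenever its coordinate has moved by $\eta/\ell_e$ since its last report. Adding $\alpha p$ takes amortized time $\gamma(1+|\alpha|\lambda_p/\eta)$.*

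Part (a) is the dynamic sparse neighborhood cover of Chen et al. (2024), which builds on Kyng et al. (2024). It is applied at $O(\log m)$ radii after the usual degree reduction. Part (b) is the tree cut sparsifier of van den Brand et al. (2024). Parts (c) and (d) are the min-ratio cycle and cut structures of these two papers, together with their routines for applying a path or a cut. We assume $\gamma\ge\log^3m$.

### 3.2 Properties of sparse classes

We first construct a short element of a sparse class, and then maintain one under length changes. In the next two lemmas, $d$ is given by multiples of some $\xi=m^{-O(1)}$, each with $\operatorname{polylog}m$ bits.

**Lemma 3.2.** *Let $d$ be $k$-sparse, let $Q$ be a set of at most $k$ arcs, and put $\mu=\min_{x\in d+W}\sum_{e\notin Q}\ell_e|x_e|$. In amortized time $\widehat O(k)$ we can find $f\in d+W$ that equals $\sum_p\alpha_pp$ outside $Q$ and satisfies*
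$$\operatorname{cost}(f):=\sum_p|\alpha_p|\lambda_p\le\gamma\mu .$$
*Each arc occurs at most $2\gamma$ times in these pieces, and its occurrences can be listed in time $\widehat O(1)$.*

*Proof.* In the cycle case, delete $Q$ from the structure. Mark the designated copies of the demand vertices and of the ends of $Q$. Dynamic trees express the minimal subforest connecting the marked nodes as $O(\gamma k)$ edge-disjoint paths. Identify marked copies of the same vertex, add the arcs of $Q$ with length zero, and solve the resulting undirected transshipment problem. Outside $Q$, an optimal $x$ decomposes into paths between marked vertices, so (a) gives the bound.

In the cut case, let $A$ be the union of $Q$ and the support of $d$, and delete $A$ from the structure. On the tree paths from the ends of $A$ to the root, minimize
$$\sum_{\text{tree edges }a}\lambda_a|(\nabla h)_a|+\sum_{e\in A\setminus Q}\ell_e|d_e+(\nabla h)_e| .$$
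This is the dual of a minimum-cost circulation problem of size $O(\gamma k)$. Extend $h$ as a constant over each hanging subtree, and put $f=d+\nabla h$. For the bound, apply (b) to every level set of an optimal potential. The inclusion-minimal minimum tree cuts are nested, so they define a function $h$ of value at most $\gamma\mu$. ∎

We take basic solutions, so the entries of $f$ are multiples of $\xi$ and exceed those of $d$ by at most a polynomial factor.

**Lemma 3.3.** *There is $\beta=m^{o(1)}$ such that the following holds for every $Z\ge1$. Let $d$ be $k$-sparse with small entries, and let the lengths change adaptively as a parameter $\theta$ increases. We can maintain $f\in d+W$ and a number $\operatorname{cost}\ge\|f\|_\ell$. If $\nu$ changes have occurred so far and $\Omega=\int\operatorname{cost}\,d\theta$, then*
$$\Omega\le\beta\int\operatorname{opt}(d)\,d\theta+k+\nu/Z. \tag{3}$$
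*The time spent is $\widehat O(k+\nu+Z\Omega)$.*

*Proof.* Put $B=2^{\sqrt{\log m\log\gamma}}$, $k_i=k/B^i$ and $Z'=B^2Z$. Let $L$ be the last index with $k_L\ge1$.

*The structure.* Level $i\le L$ stores a class $d_i$, a vector $f_i\in d_i+W$, and the set $Q_i$ of arcs changed since its last reset. Here $d_0=d$, and $d_{i+1}$ is the restriction of $f_i$ to $Q_i$. Each level has its own copy of Theorem 3.1, which is updated only when $f_i$ is computed.

To *refresh* level $i$, compute $f_i$ from $(d_i,Q_i)$ by Lemma 3.2 and reset level $i+1$. To *reset* a level, empty its set $Q_i$ and refresh it. Two rules govern these operations.

* When an arc $e$ changes, add it to every $Q_i$. Its value passes down through the levels, which alters each $d_i$ and $f_i$ only at $e$. Then reset the first level with $|Q_i|>k_{i+1}$.
* Refresh level $i$ whenever $\Omega$ has grown by $k_i/Z'$ since $f_i$ was last computed.

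Let $f$ be the sum of the restrictions of the $f_i$ to $E\setminus Q_i$. The first rule keeps $Q_L$ empty, so $f\in d+W$. Let $\operatorname{cost}_i$ be the cost of $f_i$ when it was computed, and put $\operatorname{cost}=\sum_i\operatorname{cost}_i$.

*Quality.* Let $\mu_i$ be the current value of $\mu$ for $(d_i,Q_i)$. Then
$$\mu_i\le\operatorname{opt}(d_i)\le\operatorname{opt}(d)+\sum_{h<i}\operatorname{cost}_h. \tag{4}$$
Between resets, $\mu_i$ does not increase, because nothing changes outside the growing set $Q_i$. By (4) and integrality, $\mu_i$ is zero or lies between $m^{-O(1)}$ and $m^{O(1)}$.

Call an interval between two computations of $f_i$ *bad* if $\mu_i$ falls below half its initial value during it. There are $O(\log m)$ bad intervals per reset. Outside all bad intervals, $\operatorname{cost}_i\le2\gamma\mu_i$ for every $i$, so (4) gives $\operatorname{cost}\le(1+2\gamma)^{L+1}\operatorname{opt}(d)$.

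The number of resets of level $i$ is at most
$$1+\sum_{h\le i}\frac{\nu}{k_{h+1}}+\sum_{h<i}\frac{Z'\Omega}{k_h}\le1+\frac{2B\nu+2Z'\Omega/B}{k_i}.$$
Each bad interval of that level contributes at most $k_i/Z'$ to $\Omega$. All bad intervals together therefore contribute
$$O\big((L+1)B^{-1}\log m\big)\,(k+\nu/Z+\Omega)\le\tfrac12(k+\nu/Z+\Omega).$$
This proves (3) with $\beta=2(1+2\gamma)^{L+1}=m^{o(1)}$. The same counts bound the time, since one computation at level $i$ takes $\widehat O(k_i)$. ∎

A real class need not be sparse, so we approximate it by sparse ones. The cut case propagates values through an expander, an idea familiar from unique games (Arora et al., 2008).

**Lemma 3.4.** *There is $\beta_0=m^{o(1)}$ with the following property. Given a real $k$-sparse class $d$, in amortized time $\widehat O(k)$ we can find a $\lfloor k/2\rfloor$-sparse class $d'$ and a number $\epsilon\ge|d-d'|$. With high probability, $\epsilon\le m^{O(1)}\sigma_{k/\beta_0}(d)$.*

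*Proof.* Put $D=k/\beta_0$ and $\sigma=\sigma_D(d)$. In the cycle case, at most $2D$ demands exceed $\sigma$ in absolute value. Keep the largest demands and merge the others into one vertex.

In the cut case, let $A$ be the support of $d$. Some $h$ satisfies $|d_e+(\nabla h)_e|\le\sigma$ outside at most $D$ *exceptional* arcs. After increasing the tolerance to $3m\sigma$, we may take $h$ constant on each component of the nonexceptional arcs of $E\setminus A$. Use the tree (b) for $E\setminus A$ with unit lengths, rounding capacities down to integers. Separating these components extends $h$ to the tree so that it jumps across edges of total capacity at most $2\gamma D$.

Contract each tree edge whose capacity exceeds the number of ends of $A$ below it. Shifting $h$ below such an edge removes its jump, and spoils fewer arcs of $A$ than the capacity of that edge. Replace each remaining tree edge $a$ by $\lambda_a$ parallel edges of value zero, and add $A$. This gives a multigraph $H$ with $O(\gamma k)$ edges. The function $h$ satisfies all but $O(\gamma D)$ of them within the tolerance.

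By expander decomposition (Saranurak and Wang, 2019), removing at most $k/8$ edges leaves components of conductance $m^{-o(1)}$, in time $\widehat O(k)$. Hence, for some $q=m^{o(1)}$, a lazy $q$-step walk in a component reaches each vertex with at least half its stationary probability.

In each component choose a root from the stationary distribution. For each vertex $v$, sample a $q$-step walk from the root conditioned to end at $v$. This takes $\widehat O(k)$ time in total: compute the $q$ forward distributions to polynomial precision, and sample backwards. Define $h'_v$ by setting $h'=0$ at the root and solving $d+\nabla h'=0$ step by step along this walk.

Each move of a stationary walk uses a uniformly random edge. So the vertices whose walks meet an unsatisfied edge have expected total degree $O(q\gamma D)$. A satisfied edge between two other vertices of one component has residual $|d+\nabla h'|\le m^{O(1)}\sigma$. For suitable $\beta_0$, with probability at least $1/2$, at most $k/2$ edges of $H$ have a larger residual.

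Keep the $\lfloor k/2\rfloor$ largest residuals, retaining a tree edge only if all its copies are kept. They define $d'$, where a retained tree edge contributes its residual to each arc of $E\setminus A$ that crosses it. These arcs can be listed using (d). Let $\epsilon$ be the sum of the discarded residuals. Repeat $O(\log m)$ times and take the least $\epsilon$. ∎

**Corollary 3.5.** *Let $I=\lceil\log_22m\rceil$. While arcs are being freed, we can maintain $\lfloor2^i\rfloor$-sparse classes $d^i$ and numbers $\epsilon_i$, for $-1\le i\le I$, in total time $\widehat O(m)$. With high probability,*
$$|d-d^i|\le\epsilon_i\le m^{O(\log m)}\,\sigma_{2^i/\beta_0}(d).$$

*Proof.* Take $d^I=d$ and $\epsilon_I=0$. Obtain $d^i$ from $d^{i+1}$ by Lemma 3.4, adding the errors. Rebuild $d^i$, and all lower levels, once more than $2^i/\beta_0$ arcs have been freed since it was built. The value of $\sigma_{2^{i+1}/\beta_0}(d)$ at the build is then at most the present value of $\sigma_{2^i/\beta_0}(d)$. The bound follows by downward induction. ∎

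### 3.3 Complexity analysis

Put $Y=1+\|w\|_1$, $X_0=8Ym^2$, $R=2mX_0+m^2$ and $X_1=8mR$. Define
$$\ell(x)=\frac1{\min\{X_1,\max\{1,x\}\}},\qquad \kappa=\frac1{8\beta},\qquad \zeta=\frac\kappa{10\gamma}.$$

The algorithm keeps $x$ implicitly, together with an explicit $\bar x$ satisfying $|x_e-\bar x_e|\,\ell(\bar x_e)\le\zeta$. It uses the lengths $\ell_e=\ell(\bar x_e)$ and the gradients $g_e=w_e/(2Y)-\ell_e+1/X_1$. Note that $|\ell(x_e)-\ell_e|\le2\zeta\ell_e$. The parameters $Z$ and $1/\eta$ are chosen in the proof, and both are $m^{o(1)}$.

**Algorithm 1: PredictorCorrector.** Start with $x=0$ and $\Delta=\infty$. While $\epsilon_{-1}>0$, run the following *phase*.

1. Set $\Delta\leftarrow\min\{\Delta/2,\epsilon_{-1}\}$. Take the least $i$ with $\epsilon_i\le\Delta/8$. Round $d^i/\Delta$ to a $2^i$-sparse class $d'$ with $|d'-d/\Delta|\le1/4$.
2. Let $\theta$ run from 0 to 1. Whenever Theorem 3.1(c) gives $g^\top p\le-(\kappa/\gamma)\lambda_p$, pause and add $\eta p/\lambda_p$ to $x$ (*corrector*). Otherwise move $x$ with the velocity $f\in d'+W$ of Lemma 3.3 (*predictor*).
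3. Free every arc with $\bar x_e\ge X_0$.

**Output:** any feasible $y$ in (2) that vanishes on the freed arcs, found by the integer solver.

**Theorem 3.6.** *Algorithm 1 returns an optimal $y$ in $\widehat O(m)$ operations. It is deterministic in the cycle case, and succeeds with high probability in the cut case.*

*Proof.* Fix a basic optimal $y^*$. By total unimodularity it is integral, with entries at most $Y$. Summing over the arcs not yet freed, define
$$P(x)=\sum_e\Big(\frac{y_e^*x_e}{2Y}+\int_{x_e}^{X_1}\big(\ell(t)-1/X_1\big)\,dt\Big).$$
Each term is nonnegative, and it is at least $|x_e|/4$ when $x_e<0$. Initially $P=O(m\log m)$.

Assume that so far $P\le m^2$ and that there have been at most $m^2$ phases. We will bound both quantities by $\widehat O(m)$, so the assumption never fails.

*Correctness.* A freed arc has $x_e\ge X_0/2$. This forces $y_e^*<1$, and hence $y_e^*=0$. At termination, $d$ agrees with an element of $W$ outside the freed arcs. Therefore the output satisfies $d^\top(y-y^*)=0$.

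*The phases.* After a phase, every remaining arc has $|x_e|\le2X_0$. Also, $x$ lies in the class of the sum of all the $d'$ used so far. It follows that $|d|\le R\Delta$. In the next phase we therefore have $|d/\Delta|\le2R$.

This makes the rounding in Step 1 possible. In the cycle case, the demands of $d^i/\Delta$ are small. In the cut case, first contract the components of the arcs outside the support, which can be read from the tree (b). Then shift by a potential so that the values vanish on a spanning forest. Each remaining value is a sum around a cycle, and so is small.

Step 1 has $i\ge0$ and $\epsilon_{i-1}>\Delta/8$. By Corollary 3.5 and the bound $|d|\le R\Delta$, more than $2^{i-1}/\beta_0$ arcs are freed within the next $O(\log^2m)$ phases. Hence the sum of $2^i$ over all phases is $\widehat O(m)$.

*Movement.* On $W$, the functionals $\nabla P$ and $g$ differ by at most $2\zeta\|\cdot\|_\ell$. A corrector step therefore lowers $P$ by at least $\kappa\eta/(2\gamma)$. While the predictor runs,
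$$|\nabla P^\top z|\le2\kappa\|z\|_\ell\qquad\text{for all }z\in W. \tag{5}$$

Let $z^*$ be a basic optimal solution of the current primal problem for $d/\Delta$. It is nonnegative, it is complementary to $y^*$, and $\|z^*\|_1\le2mR$. Choose $z\in d'+W$ with $\|z-z^*\|_1\le1/4$. Then $\nabla P^\top z\le-(1-2\zeta)\|z\|_\ell+1$. Applying (5) to $f-z$ gives
$$\frac{dP}{d\theta}\le2\kappa\operatorname{cost}-\tfrac12\operatorname{opt}(d')+1 .$$

Let $M$ be $\eta$ times the number of corrector steps, and let $\Omega$ and $\nu$ be totals over all phases. By (3),
$$P+\frac\kappa{2\gamma}(M+\Omega)\le\widehat O(m)+\nu/Z .$$
We reset $\bar x_e$ to $x_e$ only when they differ by at least $\zeta/(2\ell_e)$. Hence $\nu\le2(M+\Omega)/\zeta$. Taking $Z=8\gamma/(\kappa\zeta)$ yields $P+M+\Omega=\widehat O(m)$.

*Implementation.* The motion along a predictor piece is written to Theorem 3.1(d) when its accumulated length reaches $\eta$, or when the piece is discarded. The contribution of level $i$ to an arc is settled when that arc enters $Q_i$, and is ignored afterwards. We read $x_e$ whenever $e$ is reported by a structure or deleted from one. Unseen motion on $e$ is then $O(\gamma\eta\log m)/\ell_e$, so a suitable $\eta=m^{-o(1)}$ preserves the invariant on $\bar x$. Polynomial precision suffices for lengths, steps and $\theta$.

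A contraction moves the arcs of the side with smaller original volume, and shifts their costs so that the contracted arc has cost zero. A deletion leaves the vertex demands represented by $w$ unchanged. Freeing arcs thus causes $O(m\log m)$ updates. The total time is $\widehat O(m+M+\Omega)=\widehat O(m)$. ∎

## 4 Transport among Few Terminals

In this section $b$ is nondegenerate on a set $K$ of $k$ *terminals*, and all data are real. After replacing vertices by zero-cost cycles, we may assume that degrees are at most three and that $|V|\le m$.

The optimal potential $\pi^*$ is unique on $K$ up to a constant. We extend a potential on $K$ to the other vertices by $\pi_w=\min_{u\in K}(\pi_u+\operatorname{dist}(u,w))$, using paths with no inner terminal. Write $s^*=s^{\pi^*}$, and let $G_\tau$ consist of the arcs with $s^*_e\le\tau$. Set
$$j=\lceil\sqrt k\rceil,\qquad J=\lceil m/j\rceil,\qquad \omega(v)=1/J+\mathbf 1[v\in K]/j .$$
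The total *weight* $\omega(V)$ is $O(j)$.

The algorithm runs $\widehat O(j)$ rounds, each of cost $\widehat O(j(k+J))$. A round approximates $\pi^*$ down to the first scale at which many of its predictions fail. The time needed does not depend on how fine that scale is.

### 4.1 General setup

We use auxiliary networks with at most $m^2$ nodes. Their nodes are the terminals and copies of vertices of $G$, and each copy inherits its value of $\pi^*$. Some arcs between terminals are designated *hub arcs*. All other arcs have nonnegative cost and satisfy $s^*\ge0$.

Such a network is *$\rho$-faithful* if every arc has $s^*\ge-7\rho$, and $b$ can be routed using only tight arcs and hub arcs with $s^*\le7\rho$. The graph $G$ is $0$-faithful.

**Lemma 4.1.** *Given a $\rho$-faithful network $N$ and a potential $\pi$ on $K$, a procedure* Refine *returns $\pi'$ and $\epsilon$ in time $\widehat O(|N|)$, with*
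$$\epsilon\le\max\{28\rho,\ m^{-10}\|\pi-\pi^*\|\},\qquad \|\pi'-\pi^*\|\le m^2(\epsilon+7\rho).$$
*It does not need to know $\rho$.*

*Proof.* Discard the nodes that no terminal reaches, and extend $\pi$ by shortest paths in $N$. Every slack is then at least $-7\rho-\|\pi-\pi^*\|$. A $\pi^*$-tight path between consecutive terminals has total slack at most $\|\pi-\pi^*\|$, and only its last arc can have negative slack. So $\operatorname{err}_N(\pi)\le7\rho+2\|\pi-\pi^*\|$.

We compute $\alpha=\operatorname{err}_N(\pi)$ by binary search among the slacks. Each feasibility test is an instance of Theorem 3.6, with cost zero on the allowed arcs and cost one on artificial arcs.

Round each slack $s$ to a multiple of $\alpha/4$ in $[s+\alpha/4,s+\alpha/2]$, and cap it at $2m^2\alpha$. If $\alpha\ge28\rho$, these costs have no negative cycle, and Theorem 3.6 finds an optimal potential for them. An optimal flow uses no capped arc, because its difference from a flow on arcs of slack at most $\alpha$ would otherwise contain a cycle of positive cost. Adding the new potential to $\pi$ therefore gives error at most $\alpha/2$.

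Repeat $O(\log m)$ times, accepting only improvements, and let $\epsilon$ be the final error. Lemma 2.1 gives the second bound. ∎

Suppose Refine on $G$ returns $(\pi,\epsilon)$ with $\epsilon>0$. One of the numbers $(10+3i)m^2\epsilon$, for $0\le i\le m$, is more than $m^2\epsilon$ away from every $s^\pi_e$. Call it $\tau$. We then know $G_\tau$ exactly, and $\|\pi-\pi^*\|\le\tau/10$. Each round starts from such a pair $(\pi,\tau)$.

### 4.2 Properties of the predictions

**Clusters.** The following construction adapts the least-element method of Cohen (1997). Write $u\leadsto v$ if $u=v$ or $G_\tau$ has a path from $u$ to $v$. A *walk* is a sequence $w_0,\dots,w_{2i}$ with
$$w_{2a}\leadsto w_{2a+1}\quad\text{and}\quad w_{2a+2}\leadsto w_{2a+1}\qquad(0\le a<i).$$

Let $h=\lceil\sqrt{\log m}\rceil$. Fix an independent random order of $V$ for each position in a walk, placing the terminals first in the order for position 0. Compare walks lexicographically. Use $O(k^{1/h}\log m)$ independent repetitions, and keep them for the whole algorithm.

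For each repetition, each $i<2h$ and each vertex $v$, take the least walk $w_0,\dots,w_{2i}=v$. This defines an *entry* at $v$ with *root* $w_0$. Entries with the same repetition, index $i$ and root form a *cluster*. A cluster that contains a terminal has a terminal as its root. The *label* of the entry is
$$p_v=\sum_{a<i}\big(\operatorname{dist}(w_{2a},w_{2a+1})-\operatorname{dist}(w_{2a+2},w_{2a+1})\big),$$
with distances taken in $G_\tau$. If its walk survives in $G_\sigma$, where $\sigma\le\tau$, and its root is $z$, then
$$|\pi_v^*-\pi_z^*-p_v|\le m^2\sigma. \tag{6}$$
This holds because each distance exceeds the corresponding difference of $\pi^*$ by between $0$ and $m\sigma$.

**Lemma 4.2.** *All entries and labels can be computed in time $\widehat O(m)$. With high probability:*

*(i) For every $\tau$ and all terminals $u\leadsto v$, some cluster contains all descendants of $u$ and all ancestors of $v$.*

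*(ii) As $\tau$ decreases to zero, the walk of each entry changes $\widehat O(1)$ times.*

*Proof.* To extend the walks by a forward step, each vertex selects the ancestor with the least walk. Graph searches, run in increasing order of the walks, find these choices. Every path from $u$ to a vertex that selects $u$ consists of vertices that select $u$. So Dijkstra's algorithm on disjoint regions gives the distances. Backward steps are symmetric.

For (i), call two vertices adjacent if they have a common descendant. Let $B_i$ be the ball of radius $i$ around $u$ in this relation. The required vertices all lie in $B_1$. Some odd $i<2h$ satisfies $|K\cap B_{i-1}|\ge k^{-1/h}|K\cap B_{i+1}|$. With probability at least $k^{-1/h}$, the first terminal of $B_{i+1}$ lies in $B_{i-1}$, and it is then the root for all of $B_1$. Take a union bound over the terminals and the at most $m+1$ graphs $G_\tau$.

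For (ii), fix an endpoint, a length and a prefix. The sets of possible next vertices are nested as $\tau$ varies, so their distinct minima are records of a random order. The number $R$ of records among $a$ items satisfies $\mathbb E\,2^R=a+1$. Hence all $m^{O(h)}$ prefixes have $O(h\log m)$ least extensions. The number of distinct walks is at most $O(h\log m)^{4h}=m^{o(1)}$. ∎

**Pins, ports and lists.** In each round, make every entry at $v$ a *pin* independently with probability $\omega(v)/10$. The pins play the role of the random sample in Fineman's (2024) betweenness reduction. An entry has the weight of its vertex. With high probability, any fixed set of entries that contains no pin has weight $O(\log m)$.

Consider a cluster $Z$ with root $z$, and let $d_Z$ denote distance in $G_\tau[Z]$. A terminal has a *source port* in $Z$ if all its descendants lie in $Z$. It has a *sink port* in $Z$ if all its ancestors do.

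Suppose that a source port of $u$ reaches no pin of its cluster, at the start or at the end of a round. Then $u$ has $O(J\log m)$ descendants, of which $O(j\log m)$ are terminals. We run Dijkstra's algorithm from $u$ and store a *list arc* to each terminal reached, with the distance as its cost. From then on, $u$ receives no source ports. Sink ports are treated symmetrically. Among parallel list arcs we keep the cheapest. In total there are $O(kj\log m)$ list arcs, and finding them takes $\widetilde O(kJ)$ time.

For the remaining ports, put
$$L_u=\max_{\text{pins }y\in Z}\big(p_y-d_Z(u,y)\big),\qquad U_v=\min_{\text{pins }y\in Z}\big(p_y+d_Z(y,v)\big).$$
A source port gets the hub arc $u\to z$ of cost $-L_u$. A sink port gets the hub arc $z\to v$ of cost $U_v$. The set
$$\Gamma_u=\{w\in Z:\ p_w-d_Z(u,w)>L_u\}$$
is a pin-free prefix of an order that does not depend on the pins. Hence
$$\omega(\Gamma_u)=O(\log m), \tag{7}$$
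and the symmetric statement holds for sink ports.

The network $N_0$ consists of the following parts.

* The terminals, and a separate copy of each $G_\tau[Z]$.
* A zero-cost arc from $u$ to its copy for each source port, and from the copy to $v$ for each sink port.
* The hub arcs of the ports.
* Each list arc whose ends share a cluster, assigned to its two entries in one such cluster.

**The target scale.** Let $\sigma\ge0$ be the least number with these three properties.

* **(S1)** The entries whose walks do not survive in $G_\sigma$ have total weight less than 1.
* **(S2)** Their vertices meet fewer than $k$ list arcs.
* **(S3)** Fewer than $j$ ports lose all their paths to or from pins in $G_\sigma$.

Call these entries *unsound* and the others *sound*. Put $\rho_0=2m^2\sigma$. The algorithm does not know $\sigma$.

The least scale satisfying (S1) is independent of the pins. So with probability at least $0.9$ all pins are sound, and we assume this from now on. By (6), each port's hub arc has slack at least $-\rho_0$. Its slack is at most $\rho_0$ unless the port is counted in (S3).

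The network $N_0$ is $\rho_0$-faithful. To see this, decompose an optimal flow into tight paths between terminals. Each path is represented by a tight list arc or, by Lemma 4.2(i), by a path through two ports of one cluster.

**Measuring progress.** The *prediction arcs* on $K$ are of four kinds:

* a *label arc* $z\to v$ of cost $p_v$ for each terminal entry;
* the hub arcs of the ports;
* the list arcs of $N_0$;
* a *pair arc* $u\to v$ of cost $d_Z(u,v)$ for each source port and sink port of the same cluster.

The pair arcs are not computed. The *value* of an arc is $|s^*_e|$. An entry or port has the value of its label arc or hub arc.

Order the label and hub arcs first. Order the other arcs by independent uniform priorities in $[0,1]$, drawn when needed. Let $T_\rho$ be the greedy spanning tree, in this order, of the arcs of value at most $\rho$. It spans $K$ because the tight list and pair arcs do.

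Give *mass* 1 to each label arc, each hub arc of a port, and each arc that lies in some $T_\rho$ with $\rho\ge\rho_0$. Give an additional mass $1/k$ to each list arc. Let $\Phi(\rho,\tau)$ be the total mass of the arcs with values in $(\rho,\tau]$.

**Lemma 4.3.** *For a suitable power of two $T=O(j\log m)$, we have $\Phi(\rho_0,\infty)<T$ with probability at least $0.9$.*

*Proof.* By (S1) and (S3), label arcs and hub arcs contribute less than $j$ each. The additional masses total $O(j\log m)$.

The label arcs connect $K$, by Lemma 4.2(i). Contracting the sound ones therefore leaves at most $j$ nodes. Fix $q\le1/2$. Scan the other arcs of priority below $2q$ in increasing order of value, and maintain a forest of those with priority below $q$. An arc not yet spanned joins the forest with probability $1/2$, so in expectation there are at most $2j$ such arcs. This is the sampling argument of Karger et al. (1995).

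These arcs include every arc of priority in $[q,2q)$ that belongs to some $T_\rho$ with $\rho\ge\rho_0$. Sum over $O(\log m)$ dyadic values of $q$; in expectation, at most one arc has a smaller priority than all of them. Markov's inequality finishes the proof. ∎

### 4.3 Complexity analysis: bounding the cost of a round

A round is a recursion with arguments $(N,\pi,\tau,t)$. The call is *valid for* $\rho\ge\rho_0$ if
$$\|\pi-\pi^*\|\le\tau/10,\qquad \rho_0\le\tau/10,\qquad \Phi(\rho,\tau)<t, \tag{8}$$
and $N$ is either $N_0$ or was produced by a parent call that is valid for some $\rho'\le\rho$.

An arc is *closed* if $|s_e^\pi|>\tau/2$. An entry or port is closed if its arc is. Closed objects have value greater than $0.4\tau$, and all others have value at most $\tau$.

The procedure Reduce forms a smaller network $N'$ in three steps. Here $d$ denotes distance within the remaining part of a cluster's copy, so $d\ge d_Z$.

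1. *Replace the closed ports.* Consider each source port $u$ and sink port $v$ of one cluster, at least one of them closed, with $\pi_u+d(u,v)-\pi_v\le\tau/5$. Add a *direct arc* $u\to v$ of cost $d(u,v)$. Then delete the closed ports.
2. *Prune the copies.* Optimizing over the remaining ports, define
$$\operatorname{gain}(w)=\max_v\big(U_v-d(w,v)\big)-\min_u\big(L_u+d(u,w)\big).$$
Keep only the $atJ\log m$ copies of largest gain, where $a$ is a sufficiently large constant.
3. *Prune the list arcs.* Delete the closed ones, and keep the remaining arcs at closed entries. Among the rest, keep the $2kt$ arcs with the largest $|C_{uv}+p_u-p_v|$, and call the others *flat*. An entry is *out-heavy* if at least $t$ flat arcs leave it, and *in-heavy* if at least $t$ enter it. Add a hub arc $u\to z$ of cost $-p_u$ for each out-heavy entry, and a hub arc $z\to v$ of cost $p_v$ for each in-heavy entry. Delete the flat arcs that lead from out-heavy to in-heavy entries.

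Direct arcs and hub arcs are never deleted.

**Lemma 4.4.** *In a call valid for $\rho$, the network $N'$ is $\rho$-faithful and has size $\widehat O(t(k+J))$. Step 2 deletes only copies of gain at most $4\rho$. Reduce takes time $\widehat O(|N|)$, plus $\widehat O(J)$ for each port it closes.*

*Proof.* *Step 1.* Compute $\lambda_w=\min_v(d(w,v)-\pi_v)$ over the sink ports. The reduced costs $C_{ww'}+\lambda_{w'}-\lambda_w$ are nonnegative. For a closed source port $u$, Dijkstra's algorithm can therefore explore exactly the copies with
$$\pi_u+d(u,w)+\lambda_w\le\tau/5 .$$
This finds all its direct arcs. Every explored copy has $\pi_u^*+d(u,w)-\pi_w^*\le0.3\tau$. If $w$ is sound, then
$$p_w-d_Z(u,w)\ge\pi_u^*-\pi_z^*-0.4\tau>L_u ,$$
because the port is closed. Thus $w\in\Gamma_u$.

By (7) and (S1), the explored set has weight $O(\log m)$. It contains $O(J\log m)$ copies and yields $O(j\log m)$ direct arcs. Sink ports are symmetric. Fewer than $j$ ports have value above $\rho_0$, so $N'$ has $O(j^2\log m)=O(k\log m)$ direct arcs. Every tight path through a deleted port has been replaced by a tight direct arc.

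*Step 2.* Let $w$ be sound with gain greater than $4\rho$. Up to symmetry, some remaining source port has $p_w-d(u,w)-L_u>2\rho$. Then $w\in\Gamma_u$, and
$$\pi_u^*-\pi_z^*-L_u\ge\pi_w^*-\pi_z^*-d(u,w)-L_u>\rho .$$
By (8), fewer than $t$ remaining ports have such a value. There are fewer than $J$ unsound entries. So $O(tJ\log m)$ copies have gain above $4\rho$, and all of them are kept.

Suppose a tight path from $u$ to $v$ meets a deleted copy. The slacks of the two hub arcs sum to $U_v-L_u-(\pi_v^*-\pi_u^*)\le4\rho$. Each is at least $-\rho_0$, so each is at most $5\rho$. We reroute the flow along $u\to z\to v$.

*Step 3.* Closed list arcs are not tight. Entries of value above $\rho_0$ are unsound, so they meet fewer than $k$ list arcs. By (8), fewer than $kt$ remaining list arcs have value above $\rho$. Hence every flat arc satisfies $|C_{uv}+p_u-p_v|\le3\rho$.

Put $\delta_v=\pi_v^*-\pi_z^*-p_v$, so that
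$$s^*_{uv}=(C_{uv}+p_u-p_v)+\delta_u-\delta_v\ge0 .$$
Fewer than $t$ entries that are not closed have $|\delta|>\rho$. So an out-heavy entry $u$ has a flat arc to an entry with $|\delta_v|\le\rho$, which gives $\delta_u\ge-4\rho$. Likewise, $-\delta_v\ge-4\rho$ for each in-heavy entry $v$. These numbers are the slacks of the new hub arcs.

For a deleted tight arc $uv$, the two slacks sum to at most $3\rho$. Each is then at most $7\rho$, and we reroute the flow through $z$.

At most $2t$ flat arcs remain per terminal entry, on average. Each of the $O(\log m)$ levels of the recursion adds $\widehat O(k)$ hub arcs. The size bound follows. ∎

At the bottom of the recursion, the predictions determine the answer.

**Lemma 4.5.** *Suppose a call with $t=1$ is valid for some $\rho\le\tau/10$. After Reduce, we can find in time $\widehat O(k)$ a potential $\widetilde\pi$ with $\|\widetilde\pi-\pi^*\|\le k\rho$.*

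*Proof.* Since $\Phi(\rho,\tau)<1$, every arc of $T_\tau$ has value at most $\rho$. It suffices to find $T_\tau$ and make its arcs tight.

Collect the label arcs, the hub arcs of the ports, the list arcs of $N_0$ at closed entries, and the direct arcs of $N'$. Give each direct arc the priority of its pair arc, and discard all closed arcs. There remain $\widehat O(k)$ arcs, each representing a prediction arc of value at most $\tau$. We show that they include all arcs of $T_\tau$ with their exact costs. Their greedy tree is then $T_\tau$.

This is immediate for label and hub arcs. A list arc of $T_\tau$ is not spanned by its two label arcs. So one of its entries has value above $\tau$, and that entry is closed.

For a pair arc $uv$ of $T_\tau$, one of the two ports likewise has value above $\tau$. Hence
$$U_v-L_u-d_Z(u,v)>\tau-\rho_0-\rho>4\rho .$$
By Lemma 4.4, a shortest path from $u$ to $v$ survives in every ancestor call while both ports remain. One port is closed in an ancestor call or in the present call. The thresholds $\tau$ in Algorithm 2 do not increase along the recursion, so the first such call adds the direct arc, with cost $d_Z(u,v)$. ∎

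**Algorithm 2: Advance$(N,\pi,\tau,t)$.**

1. Compute $N'$ by Reduce.
2. If $t=1$, apply Refine on $N'$ to both $\pi$ and $\widetilde\pi$. Return the result with the smaller $\epsilon$.
3. Compute $(\pi_1,\epsilon_1)=\text{Refine}\big(N',\text{Advance}(N',\pi,\tau,t/2)\big)$, and put $\tau'=\min\{\tau,20m^2\epsilon_1\}$.
4. Compute $(\pi_2,\epsilon_2)=\text{Refine}\big(N',\text{Advance}(N',\pi_1,\tau',t/2)\big)$.
5. Return the $\pi_i$ with the smaller $\epsilon_i$.

A call that exceeds $\widehat O(t(k+J))$ operations, not counting its recursive calls, stops and returns its input.

**Lemma 4.6.** *Advance$(N_0,\pi,\tau,T)$ takes $\widehat O(j(k+J))$ operations. If it is valid for $\rho_0$, its output is within $35m^2\rho_0$ of $\pi^*$.*

*Proof.* There are $T/t$ calls with parameter $t$, which gives the time bound.

We prove by induction on $t$ that a call valid for $\rho$, which closes at most $2t$ ports, returns a potential within $35m^2\rho$ of $\pi^*$. A valid top call closes fewer than $T$ ports, by (8). By Lemma 4.4, such calls respect the time limit. By Lemma 4.1, it suffices that one of the two candidates has $\epsilon\le28\rho$.

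Let $t=1$. If $\rho>\tau/10$, then $\|\pi-\pi^*\|\le\rho$. Otherwise Lemma 4.5 applies. In either case one candidate has $\epsilon\le28\rho$.

Let $t>1$, and let $\rho_1\ge\rho$ be least with $\Phi(\rho_1,\tau)<t/2$. The first recursive call is valid for $\rho_1$ and closes no ports. Therefore
$$\epsilon_1\le\max\{28\rho,\ 35m^{-8}\rho_1\}.$$
If $\epsilon_1\le28\rho$, we are done. Otherwise $10\rho<\tau'<\rho_1\le\tau$ and $\|\pi_1-\pi^*\|\le\tau'/10$.

By the minimality of $\rho_1$, we have $\Phi(\tau',\tau)\ge t/2$, and hence $\Phi(\rho,\tau')<t/2$. The second call is thus valid for $\rho$. The ports it closes have values in $(\rho,\tau]$, so there are fewer than $t$ of them. Induction and Lemma 4.1 give $\epsilon_2\le28\rho$. ∎

### 4.4 Complexity analysis: bounding the number of rounds

**Algorithm 3: FewTerminals.** Start with $(\pi,\epsilon)=\text{Refine}(G,0)$. While $\epsilon>0$, run the following round.

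1. Determine $\tau$ and $G_\tau$. Create the lists for the ports of the previous round that have lost all their pins.
2. Compute the entries, pins, new lists and $N_0$.
3. Apply Refine on $G$ to both $\pi$ and Advance$(N_0,\pi,\tau,T)$. Keep the result with the smaller $\epsilon$.

**Theorem 4.7.** *With high probability, an optimal potential can be found in $\widehat O(m\sqrt k+k^2)$ operations.*

*Proof.* The thresholds $\tau$ decrease from round to round. With probability at least $3/4$, a round has sound pins and satisfies Lemma 4.3. Call such a round *successful*.

In a successful round, either $\|\pi-\pi^*\|\le\tau/10<\rho_0$, or the call to Advance is valid for $\rho_0$. In both cases, one input to Refine is within $70m^4\sigma$ of $\pi^*$. The new error is therefore at most $70m^{-6}\sigma$. Either the algorithm stops, or the next threshold is below $\sigma$ and violates one of (S1)–(S3). We count the rounds of each kind.

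* If (S1) fails, entries of total weight at least 1 change their walks. By Lemma 4.2(ii), this happens $\widehat O(\omega(V))=\widehat O(j)$ times.
* If (S2) fails, at least $k$ list arcs see a walk change at an endpoint. Each of the $O(kj\log m)$ list arcs sees $\widehat O(1)$ changes, so this happens $\widehat O(j)$ times.
* If (S3) fails, at least $j$ ports lead to new lists. A terminal has $\widehat O(1)$ ports and receives at most two lists, so this happens $\widehat O(k/j)=\widehat O(j)$ times.

The expected number of rounds is thus $\widehat O(j)$. The expected total cost is $\widehat O(j^2(k+J))=\widehat O(k^2+m\sqrt k)$. The stopping test certifies optimality, so $O(\log m)$ restarts give high probability. ∎

## 5 The General Problem

We first show how to recover a flow from a potential, following the isolation argument of Fenner et al. (2016).

**Lemma 5.1.** *Given an optimal potential, an optimal flow can be found with high probability in $\widehat O(m)$ operations.*

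*Proof.* Every feasible flow on the tight arcs is optimal. Give these arcs independent random costs in $\{1,\dots,m^{O(1)}\}$. Find an optimal potential for the new costs by Theorem 3.6, and keep only its tight arcs. Feasibility is preserved, and every surviving undirected cycle has signed cost zero.

With high probability, the first such step removes all cycles of length at most four. For even $q\ge4$, a graph with no cycle of length at most $q$ has at most $n^4$ cycles of length at most $2q$ (Fenner et al., 2016). Each further step therefore doubles the excluded length. After $O(\log m)$ steps a forest remains, and $b$ determines the flow on it. ∎

**Theorem 5.2.** *There is a strongly polynomial Las Vegas algorithm that solves transshipment, and hence the OT problem (1), with arbitrary real data in*
$$\big(nm^{2/3}+m\sqrt n\,\big)\,m^{o(1)}$$
*expected operations. In particular, minimum-cost flow with arbitrary real costs, capacities and demands takes $m^{5/3+o(1)}$ expected operations.*

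*Proof.* Add $\varepsilon(1,\dots,1,1-n)$ to $b$, where $\varepsilon>0$ is a symbolic infinitesimal. This makes $b$ nondegenerate on $V$. All operations on demands are linear, so a time-limited run behaves as it would for a sufficiently small real $\varepsilon$. The optimal potential for the perturbed demands is also optimal for the original ones.

As in Orlin (1993), we repeatedly identify tight arcs and contract them. Before each contraction we replace the costs by the slacks just computed, which keeps the costs nonnegative. Put $k=\min\{n,\lceil m^{2/3}\rceil\}$. While $n'>k$ vertices remain, let $\beta$ be the $k$-th largest value of $|b_v|$, and perform two steps.

*Step A.* Keep the $k-1$ largest demands in absolute value, and collect all the others at the $k$-th vertex. The resulting $b'$ is nondegenerate on $k$ terminals, and $\|b-b'\|_1\le2n\beta$. Solve this instance by Theorem 4.7 and Lemma 5.1. Contract every arc with flow above $2n\beta$, as Lemma 2.2 permits. Afterwards, every demand has absolute value at most $2n(m+1)\beta$.

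*Step B.* Put $\Delta=\beta/(4n^2(m+1))$, so that $b/\Delta$ is small. Let $n''$ be the current number of vertices, and skip this step if $n''=1$. Choose an integer vector $b''$ with zero sum, with all entries congruent to 1 modulo $n''$, and with $\|b''-b/\Delta\|_1\le2n^2$. This vector is nondegenerate.

The cut case of Theorem 3.6 gives an optimal flow for $b''$. Its support is connected, and therefore determines the optimal potential. Contract every arc with flow above $2n^2$, again by Lemma 2.2. Every demand now has absolute value at most $2n^2(m+1)\Delta<\beta$.

Each of the $k$ vertices that had $|b_v|\ge\beta$ has therefore been merged with another vertex, and the number of vertices has dropped by at least $k/2$. After $O(n/k)$ repetitions, Theorem 4.7 solves the remaining instance. Undoing the contractions and cost changes gives the optimal potential. Lemma 5.1 then gives an optimal flow for the unperturbed demands.

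Since $k^2=O(m\sqrt k)$, the total cost is
$$\widehat O\Big(\frac nk\,\big(m\sqrt k+k^2\big)\Big)=\widehat O\big(nm^{2/3}+m\sqrt n\,\big).$$
We check feasibility and complementary slackness in linear time, and restart if the check fails or the time limit is exceeded. The bound for minimum-cost flow follows from the reduction in Section 2. ∎

## 6 Discussion

We have shown that exact optimal transport and minimum-cost flow can be solved polynomially faster than by Orlin's algorithm, with no assumption on the numbers in the input. The result is theoretical. The data structures of Theorem 3.1 have large subpolynomial overheads, and we report no experiments.

The exponent $5/3$ balances two costs. Predictions are rebuilt for every batch of $k$ terminals, which costs $m^2/\sqrt k$ in total. Each correction touches all terminals of its batch, which costs $mk$ in total. A smaller exponent would follow from reusing predictions across contractions, or from making the corrections local. We do not know whether almost-linear time is attainable when both kinds of data are real, or whether Theorem 5.2 has a deterministic counterpart.
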